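\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{que}[thm]{Question}
\newtheorem{facts}[thm]{Fact}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\wt}{\operatorname{w}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\be}{\mathbf e}

\title{Contractible 4-manifolds with many 1-handles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57R65, 57K40, 20F05}
\keywords{handle decomposition, contractible 4-manifold, elliptic surfaces, equations over groups}

\begin{document}

\begin{abstract}
We show that there is no bound on the number of 1-handles that a compact simply-connected 4-manifold can require.
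For every $k$ we construct a contractible 4-manifold whose minimal number of 1-handles is exactly $k$, the minimum being taken over all handle decompositions, with or without 3-handles.
Any simply-connected 4-manifold $W$ with the same boundary needs at least $k-b_2(W)$ 1-handles.
Hence neither the sum with a fixed elliptic surface nor a fixed number of stabilizations removes the 1-handles of all contractible 4-manifolds.
The proof is a Borsuk--Ulam argument for families of $SO(6)$-representations.
The case of closed manifolds is not settled here.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{1-handles of a simply-connected 4-manifold.}
All 4-manifolds in this article are smooth, compact, connected and oriented.
We write $h_1(W)$ for the least number of 1-handles in a handle decomposition of $W$.
In dimensions at least five, a simply-connected manifold can be built without 1-handles.
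In dimension four this is a well-known problem.

\begin{prob}[{\cite[Problem 4.18]{Kir}}]
\label{kirby}
Is $h_1(X)=0$ for every closed simply-connected 4-manifold $X$?
\end{prob}

Casson observed that the answer is negative if a boundary is allowed.
His argument produces one 1-handle that cannot be removed.
It leaves open the possibility that the failure is always small, and that a fixed supply of extra 2-handles would always repair it.

\begin{prob}
\label{quant}
\
\begin{itemize}
\item Is $h_1$ bounded on simply-connected 4-manifolds, or at least on contractible ones?
\item Is there a closed simply-connected $X$ such that $h_1(X\# C)=0$ for every contractible $C$?
\end{itemize}
\end{prob}

\subsection{Known upper and lower bounds.}
The main test cases for Problem~\ref{kirby} have been the log-transformations $E(n)_{p,q}$ and the knot-surgeries $E(n)_K$ of the elliptic surface $E(n)$.
Yasui \cite{Ya} and Akbulut \cite{Akb} removed the 1-handles of $E(1)_{2,3}$, contrary to a conjecture of Harer, Kas and Kirby.
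Tange \cite{Ta} proved that $h_1(E(n)_K)=0$ when the bridge number of $K$ is at most $9n$, and that $h_1(E(n)_{p,q})=0$ when $p,q$ are coprime and $\min\{p,q\}\le 4$.
Monden and Yabuguchi \cite{MY} and Lee and Yun \cite{LY} removed both the 1-handles and the 3-handles of $E(n)_K$ for some families of fibered knots.
In \cite{Ta} the 1-handles lie in a small piece of the manifold, and each of them is paid for with spare 2-handles of $E(n)$.
This is why the method stops at a bound depending on $n$, and it is the motivation for the second part of Problem~\ref{quant}.

Much less is known about lower bounds.
Casson deduced from the theorem of Gerstenhaber and Rothaus \cite{GR} that $h_1(C)\ge 1$ for a contractible $C$ whose boundary is not simply-connected; see \cite{Kir} and \cite[Section 6]{FG}.
Akbulut and Yasui \cite[Example 7.5]{AY} noted that exotic cusp neighborhoods need a 1-handle or a 3-handle.
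Aceto, Daemi, Hom, Lidman and Park \cite{ADHLP} found homology spheres all of whose definite fillings need many 1-handles.
There the reason is that the fundamental group of the filling needs many generators.
Daemi, Liu and Miller Eismeier \cite{DLM} found homology spheres of arbitrarily large Dehn surgery number.
They use a homology cobordism invariant, which vanishes on the boundary of a contractible manifold.
Chen and Lodha \cite{CL} solved Wiegold's problem by finding finitely generated perfect groups that are not the normal closure of one element.
This excludes decompositions of certain contractible manifolds with one 1-handle and no 3-handles.
We know of no earlier lower bound for $h_1$ of compact simply-connected 4-manifolds that can be arbitrarily large.

\subsection{Main results.}
We answer both parts of Problem~\ref{quant} in the negative.

\begin{thm}
\label{main}
For every positive integer $k$ there is a contractible 4-manifold $C_k$ with $h_1(C_k)=k$.
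More precisely, $C_k$ and its boundary $Y_k$ have the following properties.
\begin{enumerate}
\item $C_k$ consists of one 0-handle, $k$ 1-handles and $k$ 2-handles, and its double is $S^4$.
\item If $W$ is simply-connected and $\partial W=\pm Y_k$, then $h_1(W)\ge k-b_2(W)$.
\item If $W$ is any 4-manifold with $\partial W=\pm Y_k$, then every handle decomposition of $W$ has at least $k$ handles of index 1 or 2.
\end{enumerate}
\end{thm}

By (2), enlarging $b_2$ by one can lower the bound by only one.
This has the following consequences for closed manifolds.

\begin{cor}
\label{cor}
Let $X$ be a closed simply-connected 4-manifold, for example $E(n)_K$, or $E(n)_{p,q}$ with $p,q$ coprime.
\begin{enumerate}
\item $X\# C_k$ is homotopy equivalent to $X$ with a point removed, and $h_1(X\# C_k)\ge k-b_2(X)$. In the two examples this bound is $k-12n+2$.
\item $C_k$ embeds in $X$ so that any handle decomposition of $X$ having $C_k$ as a subhandlebody has at least $k$ 1-handles and at least $k-b_2(X)$ 3-handles.
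\item $C_k\# l(S^2\times S^2)$ needs 1-handles if $l<k/2$, and does not if $l\ge k$.
\end{enumerate}
\end{cor}
\begin{proof}
The complement of an open ball in the interior of $C_k$ deformation retracts to the boundary of that ball.
Thus (1) and the first half of (3) follow from Theorem~\ref{main}(2).

Since the double of $C_k$ is $S^4$, we have $X=C_k\cup(X\#\overline{C_k})$.
The handles outside $C_k$, turned upside down, form a handle decomposition of $X\#\overline{C_k}$.
Its 1-handles are 3-handles of $X$, and this gives (2).

Finally, the $k$ 1-handles of $C_k$ determine $k$ disjoint null-homotopic circles.
Surgery on them with suitable framings gives $C_k\# k(S^2\times S^2)$, and each surgery trades a 1-handle for a 2-handle \cite[Sections 5.2 and 5.4]{GS}.
\end{proof}

The boundary can also be made hyperbolic, at the cost of at most one more 1-handle; see Remark~\ref{hyp}.

The \emph{weight} $\wt(G)$ of a group $G$ is the least number of elements whose normal closure is $G$.
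A bound on the weight of $\pi_1(\partial W)$ would not prove Theorem~\ref{main}, because every 3-handle of $W$ contributes an extra generator.
We need a bound that survives these generators.
Let $F_j$ be the free group of rank $j$.

\begin{thm}
\label{group}
For every positive integer $k$ there is a finitely generated perfect group $G$ such that $\wt(G*F_j)=k+j$ for all $j\ge0$.
\end{thm}

The proofs use no gauge theory, and they adapt several known ideas.
The handle count in Proposition~\ref{count} is Casson's.
Solving equations in a compact Lie group by a cohomological argument goes back to \cite{GR}, and Howie \cite{Ho} used an equivariant version to bound a weight from below.
Our use of a mod 2 Euler class was suggested by the mod 2 instanton theory of Fr\o yshov that underlies \cite{DLM}.
The proof that our group is perfect imitates the fragmentation arguments for diffeomorphism groups, as in \cite{Th1}.
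The manifolds come from Lickorish's exchange of dots and zeros \cite{Li}.
To reach the exact number $k$ we combine it with generation by conjugates, as in \cite{GA,Jo}.

Our lower bound depends only on $\pi_1(\partial W)$ and $b_2(W)$.
It therefore holds for every smooth structure on $W$, but it gives nothing when $\partial W=S^3$.
Problem~\ref{kirby} remains open, and so does the following.

\begin{que}
For fixed $n$, is $h_1(E(n)_K)$ bounded as $K$ ranges over all knots?
\end{que}

\section{Preliminaries}
\subsection{Stable weight}
For a finitely generated group $G$ we define the \emph{stable weight} by
$$\sw(G)=\min_{j\ge0}\ \bigl(\wt(G*F_j)-j\bigr).$$
Since $G*F_j$ maps onto $\Z^j$, we have $0\le\sw(G)\le\wt(G)$.
If $H$ is a quotient of $G$, then $\sw(H)\le\sw(G)$.
Since $\wt(G*F_j)\le \wt(G)+j$, Theorem~\ref{group} is equivalent to the existence of a finitely generated perfect group with $\wt(G)=\sw(G)=k$.

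\begin{lem}
\label{exact}
Let $\Gamma$ be a finitely generated perfect group with $\sw(\Gamma)\ge k$.
Then there is a finitely generated perfect group $G$ with $\wt(G)=\sw(G)=k$.
\end{lem}
\begin{proof}
Put $s=\sw(\Gamma)$, and choose $j$ and elements $r_1,\dots,r_{j+s}$ that normally generate $\Gamma*F_j$.
Their classes generate $H_1(\Gamma*F_j)=\Z^j$.
Permuting the $r_l$, inverting one, or multiplying one by another does not change their normal closure, and these moves realize all elementary row operations over $\Z$.
So we may assume that $r_1,\dots,r_j$ represent a basis of $\Z^j$.

Let $G$ be the quotient of $\Gamma*F_j$ by the normal closure of $r_1,\dots,r_{j+s-k}$.
It is finitely generated and perfect, and the remaining $k$ elements normally generate it.
Suppose that $G*F_i$ is normally generated by $i+t$ elements.
Then $\Gamma*F_{j+i}$ is normally generated by $(j+i)+(s-k+t)$ elements, so $t\ge k$.
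Hence $k\le\sw(G)\le\wt(G)\le k$.
\end{proof}

\subsection{Counting handles}
\begin{prop}
\label{count}
Let $W$ be a 4-manifold with nonempty connected boundary $Y$, and let a handle decomposition of $W$ have $n_i$ handles of index $i$.
Then $\sw(\pi_1Y)\le n_1+n_2$.
If $W$ is simply-connected, then $\sw(\pi_1Y)\le n_1+b_2(W)$.
\end{prop}
\begin{proof}
After canceling extra 0-handles against 1-handles, and 4-handles against 3-handles, we may assume that $n_0=1$ and $n_4=0$.
This does not increase $n_1$ or $n_2$.
Turn the decomposition upside down.
Then $W$ is obtained from $Y\times I$ by attaching $n_3$ 1-handles, $n_2$ 2-handles, and handles of higher index.
Thus $\pi_1W$ is the quotient of $\pi_1Y*F_{n_3}$ by $n_2$ relations, and
$$\sw(\pi_1Y)\le n_2-n_3+\wt(\pi_1W).$$
The first claim follows because $\pi_1W$ is generated by $n_1$ elements.
If $W$ is simply-connected, then $H_3(W)\cong H^1(W,Y)=0$.
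Hence $1-n_1+n_2-n_3=\chi(W)=1+b_2(W)$, which gives the second claim.
\end{proof}

\subsection{Dotted circles and ribbon disks}
We use two standard facts, for which see \cite[Sections 5.4 and 6.2]{GS}.

\begin{facts}
\label{dot}
Let $A\cup B$ be a link in $S^3$ such that $B$ is an unlink.
Put dots on $B$ and attach 0-framed 2-handles along $A$.
The boundary of the resulting handlebody is the 0-surgery on $A\cup B$.
Its fundamental group is the quotient of the free group $\pi_1(S^3-B)$ by the classes of the components of $A$.
\end{facts}

\begin{facts}
\label{ribbon}
Let $O=O_1\cup\dots\cup O_N$ be an oriented unlink, with meridians $x_1,\dots,x_N$ freely generating $\pi_1(S^3-O)$, and let $k\le N$.
For each $l>k$, join $O_l$ to some $O_{i(l)}$ with $i(l)\le k$ by a band compatible with the orientations, the bands being disjoint.
The resulting $k$-component link $A$ bounds disjoint ribbon disks in $B^4$.
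Their exterior $E$ has only handles of index at most 2, and $\partial E$ is the 0-surgery on $A$.
Moreover,
$$\pi_1E=\langle x_1,\dots,x_N\mid x_l=u_l\,x_{i(l)}\,u_l^{-1}\ \ (l>k)\rangle,$$
where $u_l$ is the word read along the core of the band attached to $O_l$.
Any words $u_l$ can be realized.
A loop in $S^3$ that misses $O$ and the bands represents in $\pi_1E$ the image of its class in $\pi_1(S^3-O)$.
\end{facts}

\subsection{A Borsuk--Ulam lemma}
\label{BUsection}
Let $D\cong(\Z/2)^6$ be the group of diagonal matrices in $O(6)$.
It acts on $SO(6)$ by conjugation, and on $SO(6)^i$ diagonally.
We write $1$ for the identity element of $SO(6)^i$.
Fix $k\ge1$ and put
$$M=(S^{5k})^6.$$
We let $\delta=\operatorname{diag}(\delta_1,\dots,\delta_6)\in D$ multiply the $a$-th factor of $M$ by $\delta_a$.
This action is free, with quotient $P=(\R P^{5k})^6$.

\begin{lem}
\label{BU}
Let $j\ge0$, and let $\rho:SO(6)^j\to SO(6)^{j+k}$ be a continuous $D$-equivariant map with $\rho^{-1}(1)=\{1\}$.
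Let $\pr:M\times SO(6)^j\to SO(6)^j$ be the projection.
Then every map $\Phi:M\times SO(6)^j\to SO(6)^{j+k}$ that is $D$-equivariantly homotopic to $\rho\circ\pr$ takes the value $1$.
\end{lem}
\begin{proof}
We use Borel equivariant cohomology with coefficients in $\F_2$.
The cohomology of a point is $R=\F_2[t_1,\dots,t_6]$, where $t_a$ is the first Stiefel--Whitney class of the character $\delta\mapsto\delta_a$.
The representation $\mathfrak{so}(6)$ of $D$ is the sum of the 15 characters $\delta\mapsto\delta_a\delta_b$ with $a<b$.
Its mod 2 Euler class is therefore
$$\varepsilon=\prod_{a<b}(t_a+t_b)\ne0.$$
The exponential map identifies a neighborhood of $1\in SO(6)^i$ equivariantly with a ball in $\mathfrak{so}(6)^i$.
By excision and the Thom isomorphism, $H^*_D(SO(6)^i,SO(6)^i-\{1\})$ is a free $R$-module on one generator $\theta_i$.
The restriction of $\theta_i$ to the fixed point $1$ is $\varepsilon^i$.

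By hypothesis $\rho$ is a map of these pairs, so $\rho^*\theta_{j+k}=\lambda\theta_j$ for some $\lambda\in R$.
Restricting to the point $1$ gives $\varepsilon^{j+k}=\lambda\varepsilon^j$.
Since $R$ is a domain, $\lambda=\varepsilon^k$.

Let $\bar\theta_i$ be the image of $\theta_i$ in $H^*_D(SO(6)^i)$, and let $Z$ be the closed manifold $(M\times SO(6)^j)/D$.
By homotopy invariance,
$$\Phi^*\bar\theta_{j+k}=\varepsilon^k\cdot\pr^*\bar\theta_j\ \in\ H^*_D(M\times SO(6)^j)=H^*(Z).$$
The class $\pr^*\bar\theta_j$ is Poincar\'e dual to the submanifold $(M\times\{1\})/D=P$ of $Z$.
Also $H^*(P)=R/(t_1^{5k+1},\dots,t_6^{5k+1})$.
The lexicographically leading monomial of $\varepsilon^k$ is $t_1^{5k}t_2^{4k}t_3^{3k}t_4^{2k}t_5^{k}$, with coefficient 1.
So for $\alpha=t_2^{k}t_3^{2k}t_4^{3k}t_5^{4k}t_6^{5k}$ we obtain
$$\langle\alpha\cdot\Phi^*\bar\theta_{j+k},[Z]\rangle=\langle\alpha\,\varepsilon^k,[P]\rangle=1.$$
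Thus $\Phi^*\bar\theta_{j+k}\neq0$.
The class $\bar\theta_{j+k}$ vanishes on the complement of $1$, so the image of $\Phi$ contains $1$.
\end{proof}

\section{Proofs}
\subsection{A perfect group of maps to $SO(6)$}
\label{perfectsection}
We write $[g,h]=ghg^{-1}h^{-1}$.
Let $\be_1,\dots,\be_6$ be the standard basis of $\R^6$, and put $J_{ab}=\be_b\be_a^T-\be_a\be_b^T\in\mathfrak{so}(6)$.
Thus $J_{ba}=-J_{ab}$.
For distinct indices $a,b,c,d$, put
$$\xi_{abcd}=\tfrac{\pi}{2}(J_{ab}+J_{cd}).$$
Let $\Xi$ be the finite set of these matrices.
Each $\exp\xi$ with $\xi\in\Xi$ has order 4.

\begin{lem}
\label{comm}
For each $\xi\in\Xi$ there are $\xi',\xi''\in\Xi$ such that
$$\exp(s\xi)=[\exp\xi',\exp(s\xi'')]\qquad\text{for all }s\in\R.$$
\end{lem}
\begin{proof}
Let $\xi=\xi_{abcd}$, and let $e,f$ be the two remaining indices.
Take $\xi'=\xi_{adbc}$ and $\xi''=\xi_{dcef}$.
The matrix $\exp\xi'$ sends $\be_d$ to $-\be_a$ and $\be_c$ to $-\be_b$, and it fixes $\be_e$ and $\be_f$.
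Hence it conjugates $\xi_{dcef}$ to $\xi_{abef}$.
The matrices $\xi_{abef}$ and $\xi_{dcef}$ commute, and $\xi_{abef}-\xi_{dcef}=\xi_{abcd}$.
\end{proof}

Fix $k\ge1$, and let $D$ and $M$ be as in Section~\ref{BUsection}.
Let $\mathcal G$ be the group, under pointwise multiplication, of continuous maps $g:M\to SO(6)$ such that $g(\delta p)=\delta g(p)\delta^{-1}$ for all $\delta\in D$ and $p\in M$.

Since $M$ is compact and the action is free, there is a finite open cover $\{U_v\}$ of $M$ with $\delta U_v\cap U_v=\emptyset$ for all $v$ and all $\delta\neq1$.
Choose a partition of unity $\{\phi_v\}$ with $\operatorname{supp}\phi_v\subset U_v$.
Choose also continuous functions $\chi_v$ with $\operatorname{supp}\chi_v\subset U_v$ and $\chi_v=1$ on $\operatorname{supp}\phi_v$.

For $\xi\in\Xi$ and a continuous function $\psi:M\to\R$ supported in some $U_v$, define
$$g(\xi,\psi)(p)=\prod_{\delta\in D}\delta\exp\bigl(\psi(\delta^{-1}p)\,\xi\bigr)\delta^{-1}.$$
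At each point at most one factor is nontrivial.
So $g(\xi,\psi)$ is the element of $\mathcal G$ that equals $\exp(\psi\xi)$ on $U_v$ and equals $1$ outside the translates of $U_v$.
If $\psi_1$ and $\psi_2$ are supported in the same $U_v$, then
\begin{equation}
\label{add}
g(\xi,\psi_1+\psi_2)=g(\xi,\psi_1)\,g(\xi,\psi_2).
\end{equation}
Let $\Gamma\subset\mathcal G$ be the subgroup generated by the finitely many elements
$$g(\xi,\chi_u\phi_v),\qquad \xi\in\Xi,\quad u,v\text{ arbitrary}.$$

\begin{prop}
\label{perfect}
The group $\Gamma$ is perfect.
For every $p\in M$, the evaluation homomorphism $\Gamma\to SO(6)$, $g\mapsto g(p)$, is nontrivial.
\end{prop}
\begin{proof}
Since $\sum_v\phi_v=1$, equation (\ref{add}) gives
$$g(\xi,\chi_u)=\prod_v g(\xi,\chi_u\phi_v)\in\Gamma$$
for all $\xi$ and $u$.
Given $p$, choose $u$ with $\phi_u(p)>0$.
Then $\chi_u(p)=1$, so $g(\xi,\chi_u)(p)=\exp\xi\ne1$.
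This proves the second claim.

For the first claim, fix a generator $g(\xi,\psi)$ with $\psi=\chi_u\phi_v$, and take $\xi',\xi''$ from Lemma~\ref{comm}.
We claim that
\begin{equation}
\label{rel}
g(\xi,\psi)=[\,g(\xi',\chi_v),\ g(\xi'',\psi)\,].
\end{equation}
Both sides are equivariant and trivial outside the translates of $U_v$, so it is enough to compare them at a point $p\in U_v$.
If $\psi(p)=0$, both sides equal $1$.
If $\psi(p)\neq0$, then $\chi_v(p)=1$, and the equality is Lemma~\ref{comm} with $s=\psi(p)$.
Both entries of the commutator in (\ref{rel}) lie in $\Gamma$.
Hence every generator of $\Gamma$ is a commutator in $\Gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{group}.}
By Lemma~\ref{exact} and Proposition~\ref{perfect}, it is enough to show that $\sw(\Gamma)>k$ for the group $\Gamma$ of Section~\ref{perfectsection}.
Suppose not.
Then for some $j\ge0$ there are elements $r_1,\dots,r_{j+k}$ that normally generate $\Gamma*F_j$.
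(If fewer suffice, we add trivial elements.)

For $p\in M$ and $z=(z_1,\dots,z_j)\in SO(6)^j$, let
$$\ev_{p,z}:\Gamma*F_j\to SO(6)$$
be the homomorphism that is evaluation at $p$ on $\Gamma$ and sends the basis of $F_j$ to $z_1,\dots,z_j$.
The map
$$\Phi:M\times SO(6)^j\to SO(6)^{j+k},\qquad \Phi(p,z)=\bigl(\ev_{p,z}(r_1),\dots,\ev_{p,z}(r_{j+k})\bigr)$$
is continuous and $D$-equivariant.

Let $\bar r_l\in F_j$ be the image of $r_l$ under the projection that kills $\Gamma$, and put $\rho(z)=(\bar r_1(z),\dots,\bar r_{j+k}(z))$.
This map is equivariant.
The elements $\bar r_l$ normally generate $F_j$, so $\rho(z)=1$ if and only if $z=1$.

Write each $r_l$ as a word in the generators of $\Gamma$ and the basis of $F_j$.
In these words replace every generator $g(\xi,\psi)$ by $g(\xi,t\psi)\in\mathcal G$, with $0\le t\le1$.
This gives an equivariant homotopy from $\rho\circ\pr$ to $\Phi$.
By Lemma~\ref{BU} there is a point $(p,z)$ with $\Phi(p,z)=1$.
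Then $\ev_{p,z}$ kills all the $r_l$, so it is the trivial homomorphism.
This contradicts Proposition~\ref{perfect}.\hfill$\Box$

\subsection{Contractible manifolds from perfect groups}
We now realize a given perfect group as a quotient of the fundamental group of the boundary of a contractible manifold.
The first step is a link made from a pure braid.

\begin{lem}
\label{link}
Let $k\le N$, and let $r_1,\dots,r_k$ be elements of the free group $F$ on $x_1,\dots,x_N$ with $r_i\equiv x_i$ modulo $[F,F]$.
Then there is an oriented link $O\cup B$ in $S^3$, with $O=O_1\cup\dots\cup O_N$ and $B=B_1\cup\dots\cup B_k$, such that the following hold.
\begin{enumerate}
\item[(a)] $O$ is an unlink, and $B$ is an unlink.
\item[(b)] $B_i$ represents the conjugacy class of $r_i$ in $\pi_1(S^3-O)=F$.
\item[(c)] In $S^3-B$, the knot $O_l$ is freely homotopic to a meridian of $B_l$ if $l\le k$, and is null-homotopic if $l>k$.
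\end{enumerate}
\end{lem}
\begin{proof}
In the interior of $D^2$ take a smaller disk $\Delta$, points $p_1,\dots,p_N$ inside $\Delta$, and points $q_1,\dots,q_k$ outside $\Delta$.
Join the $q_i$ to $\partial\Delta$ by disjoint arcs $\tau_i$ in the exterior of $\Delta$.
Identify $F$ with $\pi_1(\Delta-\{p_1,\dots,p_N\})$, so that $x_l$ is a positive loop around $p_l$.
Let $\sigma_i$ be the pure braid in which $q_i$ runs along $\tau_i$, follows a loop in $\Delta$ representing the conjugacy class of $r_i$, and returns along $\tau_i$, while all other points stay fixed.
Let $O\cup B$ be the closure of $\sigma_1\cdots\sigma_k$, where $O_l$ comes from $p_l$ and $B_i$ comes from $q_i$.

The points $p_l$ never move.
So $O$ is an unlink with group $F$, and (b) holds.
If we forget all the $p_l$, then each $\sigma_i$ becomes trivial, because $q_i$ moves in the contractible set $\Delta\cup\tau_i$, which contains no other $q_{i'}$.
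So $B$ is an unlink, and (a) holds.

Now forget all the points inside $\Delta$ except $p_l$.
Since $\pi_1(\Delta-\{p_l\})=\Z$, the braid $\sigma_i$ becomes the motion of $q_i$ around $p_l$ as many times as the exponent sum of $x_l$ in $r_i$.
This number is $1$ if $i=l$, and $0$ otherwise.
Hence $O_l\cup B$ is an unlink if $l>k$.
If $l\le k$, it is the split union of the Hopf link $O_l\cup B_l$ and an unlink.
This proves (c).
\end{proof}

\begin{prop}
\label{realize}
Let $G$ be a finitely generated perfect group that is normally generated by $k\ge1$ elements.
Then there is a contractible 4-manifold $C$, with one 0-handle, $k$ 1-handles and $k$ 2-handles, such that $\pi_1(\partial C)$ maps onto $G$ and the double of $C$ is $S^4$.
\end{prop}
\begin{proof}
Let $g_1,\dots,g_k$ normally generate $G$.
Since $G$ is finitely generated, we can extend this list to a generating set $g_1,\dots,g_N$ in which each $g_l$ with $l>k$ is conjugate to some $g_{i(l)}$ with $i(l)\le k$.
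Let $F\to G$ be the surjection $x_l\mapsto g_l$, where $F$ is free on $x_1,\dots,x_N$.
For $l>k$, choose $u_l\in F$ such that $x_l$ and $u_lx_{i(l)}u_l^{-1}$ have the same image in $G$.
Since $G$ is perfect, $[F,F]$ maps onto $G$.
So for $i\le k$ we can choose $r_i$ in the kernel of $F\to G$ with $r_i\equiv x_i$ modulo $[F,F]$.

Take the link $O\cup B$ of Lemma~\ref{link} for these $r_i$.
Attach bands to $O$ that realize the words $u_l$ as in Fact~\ref{ribbon}.
By general position we can choose them disjoint from $B$.
Let $A=A_1\cup\dots\cup A_k$ be the resulting link, where $A_i$ is the component obtained from $O_i$.
Let $Y$ be the 0-surgery on $A\cup B$.
We describe two manifolds bounded by $Y$.

First, attach 0-framed 2-handles along $B$ to the ribbon disk exterior $E$ of Fact~\ref{ribbon}, and call the result $V$.
Then $\partial V=Y$, and by Lemma~\ref{link}(b),
$$\pi_1V=\langle x_1,\dots,x_N\mid x_l=u_lx_{i(l)}u_l^{-1}\ \ (l>k),\quad r_1,\dots,r_k\rangle.$$
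This group maps onto $G$.
Since $V$ has only handles of index at most 2, the map $\pi_1Y\to\pi_1V$ is onto.
Hence $\pi_1Y$ maps onto $G$.

Second, put dots on the unlink $B$ and attach 0-framed 2-handles along $A$.
Call the result $C$.
By Fact~\ref{dot}, $\partial C=Y$.
In $S^3-B$, the knot $A_i$ is a band sum of $O_i$ with knots $O_l$, $l>k$, and these are null-homotopic by Lemma~\ref{link}(c).
So $A_i$ is freely homotopic in $S^3-B$ to a meridian of $B_i$, and $\pi_1C=1$.
As $C$ has the homotopy type of a 2-complex with Euler characteristic 1, it is contractible.

The last claim follows from Mazur's argument \cite{Ma}.
The 2-handles of $C\times I$ are attached along circles in the 4-manifold $\#k(S^1\times S^3)$ that are homotopic to the $k$ standard circles.
For circles in a 4-manifold homotopy implies isotopy, so the 2-handles cancel the 1-handles.
Thus $C\times I\cong B^5$, and the double of $C$ is $S^4$.
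\end{proof}

\subsection{Proof of Theorem~\ref{main}.}
By Theorem~\ref{group} there is a finitely generated perfect group $G$ with $\wt(G)=\sw(G)=k$.
Let $C_k$ be the manifold given by Proposition~\ref{realize} for this group.
Then (1) holds, and $h_1(C_k)\le k$.
Since $\pi_1Y_k$ maps onto $G$, we have $\sw(\pi_1Y_k)\ge k$.
Now (2) and (3) follow from Proposition~\ref{count}.
Applying (2) to $W=C_k$ gives $h_1(C_k)=k$.\hfill$\Box$

\begin{rmk}
\label{hyp}
The construction used for \cite[Corollary 4]{ADHLP} gives examples with hyperbolic boundary.
Attach a 1-handle to $C_k$.
By Myers \cite[Theorem 1.1]{My} and Thurston \cite{Th2}, the circle $S^1\times\{\mathrm{pt}\}$ in $Y_k\#(S^1\times S^2)$ is homotopic to a knot with hyperbolic exterior, and all but finitely many surgeries on this knot are hyperbolic.
Attaching a 2-handle along it with such a framing gives a contractible manifold $C'_k$ with hyperbolic boundary.
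The cobordism formed by the two new handles has fundamental group $\pi_1Y_k$.
Viewed from $\partial C'_k$ it consists of a 2-handle and a 3-handle, so $\pi_1(\partial C'_k)$ maps onto $\pi_1Y_k$.
By Proposition~\ref{count}, $k\le h_1(C'_k)\le k+1$, and statements (2) and (3) of Theorem~\ref{main} hold for $\partial C'_k$ as well.
\end{rmk}

\end{document}
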